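\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\fbl}{\mathrm{FBL}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title[Spaces without bases whose squares have unconditional bases]{Banach spaces without bases whose squares have unconditional bases}
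\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The existence of a Schauder basis is shown to depend on the field of scalars. There is a complex Banach space with no basis which has an unconditional basis as a real space. There is also a real Banach space with no basis whose complexification, and hence whose square, has an unconditional basis. Both examples come from a general theorem, valid over either field: for every abelian group $G$ of cardinality at most the continuum there are superreflexive spaces $(E_g)_{g\in G}$ with $E_g\oplus E_{g'}\simeq E_{g+g'}$, such that $E_0$ has an unconditional basis, while every other $E_g$ fails the $\pi$-property and is not isomorphic to a Banach lattice. In the complex case, inversion in $G$ corresponds to complex conjugation. As an application, a space with an unconditional basis and a space with no basis can generate lattice isometric free complex Banach lattices.
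\end{abstract}

\maketitle

\section{Introduction}

A complex Banach space $E$ can be regarded as a real space $E_\R$, and a real Banach space $F$ has a complexification $F_\C$. J. Bourgain \cite{Bourgain} discovered that $E_\R$ does not determine $E$: a space need not be isomorphic to its complex conjugate $\overline E$. Further examples are due to S. Szarek \cite{Szarek86} and N. Kalton \cite{Kalton}, and real spaces with prescribed numbers of complex structures were built in \cite{Anisca,Cuellar,Ferenczi}. D. de Hevia and P. Tradacete \cite{dHT} brought this phenomenon into the theory of Banach lattices. They constructed the free complex Banach lattice $\fbl_\C[E]$ and proved that it is lattice isometric to $\fbl_\C[\overline E]$, so that it does not determine $E$ either.

However, $E$ and $\overline E$ have the same structural properties. If one of them has a basis, or an unconditional basis, or is isomorphic to a Banach lattice, then the same is true of the other. This leaves open whether a change of scalars can create such a structure:
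\begin{enumerate}
\item[(a)] If $E_\R$ has one of these three properties, must $E$ have it?
\item[(b)] If $F_\C$, or $F\oplus F$, has one of them, must $F$ have it?
\end{enumerate}

A counterexample is a complemented subspace of a space with the property in question, and this rules out the usual obstructions. In the case of bases it must have the bounded approximation property. The first space with that property and no basis is due to Szarek \cite{Szarek87}. It has a finite-dimensional decomposition, whereas an unpublished example of C. Read, reported in \cite{Casazza}, even fails the $\pi$-property. In the case of lattices, a counterexample must solve the Complemented Subspace Problem. A non-separable solution of the latter was given in \cite{dHMST}, and the survey \cite{dHT2} lists the separable case as open. We are not aware of earlier answers to (a) or (b).

The aim of this paper is to show that all these questions have negative answers, even if one assumes an unconditional basis and asks only for a basis. This follows from a more general result (Theorem \ref{t:main}). Given an abelian group $G$ of cardinality at most the continuum, we construct separable superreflexive spaces $(E_g)_{g\in G}$, real or complex, with the following properties:
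\begin{enumerate}
\item $E_g\oplus E_{g'}$ is isomorphic to $E_{g+g'}$ for all $g,g'\in G$,
\item $E_0$ has an unconditional basis,
\item if $g\neq0$, then $E_g$ has no basis, fails the $\pi$-property, and is not isomorphic to a Banach lattice,
\item in the complex case, $\overline{E_g}$ is isomorphic to $E_{-g}$.
\end{enumerate}
These spaces are pairwise non-isomorphic, so the restriction on the cardinality is necessary. For instance, for each $m\geq2$ there is a space $E$ such that $E^k$ has a basis exactly when $m$ divides $k$, and then it has an unconditional one.

Finite cyclic groups of Banach spaces go back to the solutions of the Schroeder--Bernstein problem by W. T. Gowers \cite{Gowers96} and by Gowers and B. Maurey \cite{GM}. From \cite{GM} we take the general strategy of controlling all the operators on a space and then applying $K$-theory. A unconditional basis for which every operator is essentially diagonal first appeared in \cite{Gowers94}. Our norm is simpler than the ones in those papers, as it is given by a formula involving a random colouring of a complete graph. It transfers our questions to tuples of operators on Hilbert space. There, the model for the failure of the $\pi$-property is P. Halmos' theorem that the shift is not quasitriangular \cite{Halmos}. We also use I. D. Berg's gradual exchange technique \cite{Berg}, and obstructions for almost commuting matrices in the spirit of D. Voiculescu \cite{Voiculescu} and T. Loring \cite{Loring}. The groups arise as the extension groups of Moore spaces do in Brown--Douglas--Fillmore theory \cite{BDF}, whose relation with quasidiagonality is explained in \cite{Brown}.

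The paper is organized as follows. Section \ref{s:prelim} fixes the terminology. In Section \ref{s:construction} we associate a Banach space $X[\cA]$ with each sequence $\cA$ of tuples of self-adjoint operators, and show that operators on $X[\cA]$ give rise to operators which almost commute with these tuples (Theorem \ref{t:rigid}). In Section \ref{s:shifts} we use weighted shifts to produce tuples which, up to small errors, form a cyclic group under direct sums. Section \ref{s:index} shows that the non-zero elements of this group have no large almost commuting projections of finite rank. The main theorem is proved in Section \ref{s:groups}. Finally, in Section \ref{s:scalars} we answer (a) and (b) and return to free complex Banach lattices.

\section{Preliminaries}\label{s:prelim}

The scalar field $\K$ is $\R$ or $\C$, the symbol $\simeq$ stands for $\K$-linear isomorphism, and \emph{basis} means Schauder basis. The \emph{conjugate} $\overline E$ of a complex space $E$ is obtained by letting each scalar $\alpha$ act as $\overline\alpha$. Thus $\overline E_\R=E_\R$, and the map $(x,y)\mapsto(x+iy,x-iy)$ shows that
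\begin{equation}\label{eq:complexify}
(E_\R)_\C\simeq E\oplus\overline E.
\end{equation}
A \emph{complex Banach lattice} is the complexification of a real one. A separable space has the \emph{$\pi$-property} if its identity is the strong limit of a sequence of finite rank projections. This holds whenever the space has a basis or a finite-dimensional decomposition. The next lemma lets us treat the $\pi$-property and lattice structures together.

\begin{lem}\label{l:QR}
Let $E$ be a separable reflexive space which has the $\pi$-property or is isomorphic to a Banach lattice. There are bounded sequences $(Q_i)$, $(R_i)$ of operators on $E$ such that each $Q_i$ is a finite rank projection, $R_i\to0$ in the weak operator topology, and $Q_i+R_i^2\to I$ strongly.
\end{lem}

\begin{proof}
In the first case take $R_i=0$. In the second it suffices to consider real lattices, since the operators can then be complexified. A separable reflexive lattice is order continuous and has a weak unit. By \cite[Theorem 1.b.14]{LT} it is an ideal of measurable functions on a probability space, and its functionals are given by integration against measurable functions. Let $Q_i$ be multiplication by the indicator of the first $i$ atoms (of all of them, if there are fewer). Let $R_i$ be multiplication by the $i$th term of a Rademacher sequence on the non-atomic part, extended by zero. Order continuity gives $Q_i+R_i^2\to I$. The Rademacher sequence is weak$^*$ null in $L_\infty$, so $R_i\to0$ weakly.
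\end{proof}

Fix $d\in\N$. A \emph{system} is a $d$-tuple $\ba=(a_1,\dots,a_d)$ of self-adjoint contractions, not necessarily commuting, on a separable Hilbert space $H$. It is \emph{diagonal} if $H$ has an orthonormal basis of common eigenvectors; the joint eigenvalues are then points of $[-1,1]^d$. Direct sums of systems are taken coordinatewise, and $k\ba$ is the sum of $k$ copies of $\ba$. If $H$ is complex, the same maps form a system $\overline\ba$ on $\overline H$ and a system $\ba_\R$ on $H_\R$. As in \eqref{eq:complexify}, the complexification of $\ba_\R$ is unitarily equivalent to $\ba\oplus\overline\ba$. A diagonal system is unitarily equivalent to its conjugate. We put
$$
\dist(\ba,\ba')=\inf_{W}\max_{1\le l\le d}\|Wa_lW^*-a'_l\|,
$$
where $W$ ranges over the unitaries between the underlying spaces.

We shall use the basic $K$-theory of $C^*$-algebras, namely the index map $\partial$ of an extension, its naturality and the associated exact sequence \cite[Chapter 9]{RLL}. Given complex Hilbert spaces $(H_n)$, let $\cQ$ be the $C^*$-algebra of bounded sequences $(y_n)$, with $y_n$ an operator on $H_n$, modulo the norm null sequences. Let $\cJ$ be the closed ideal of classes of sequences of compact operators. Since $\cJ$ has an approximate unit of projections, $K_0(\cJ)$ is the Grothendieck group of the equivalence classes of projections in matrix algebras over $\cJ$ \cite[Proposition 5.5.5]{Blackadar}. Such a projection lifts to a sequence of finite rank projections, and lifts of equivalent projections eventually have equal ranks. This defines a homomorphism
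$$
\rk:K_0(\cJ)\longrightarrow \textstyle\prod_n\Z\big/\bigoplus_n\Z .
$$
If a matrix $y=(y_n)$ over $\cQ$ is invertible modulo $\cJ$, then $y_n$ is eventually Fredholm and
\begin{equation}\label{eq:index}
\rk\partial[y]=(\ind y_n)_n .
\end{equation}
Indeed, the polar decompositions of the $y_n$ give a partial isometry $v$ with the same class in $K_1(\cQ/\cJ)$, and $\partial[v]=[1-v^*v]-[1-vv^*]$.

\section{Construction of $X[\cA]$}\label{s:construction}

Throughout this section we fix $d\in\N$, a sequence of numbers $\nu_n\geq1$, and exponents
$$
1<r_1<p_1<r_2<p_2<\dots<2.
$$
We shall colour the two-element subsets of a finite set with the colours $-d,\dots,d$. A subset is an \emph{$l$-clique} if all its pairs have colour $l$. In particular, singletons are cliques of every colour.

\begin{lem}\label{l:colour}
Let $h\geq2$. For every sufficiently large $b$, the pairs in $\{1,\dots,b^2\}$ can be coloured so that the following holds. Given $2b$ distinct points $u_1,\dots,u_b,v_1,\dots,v_b$ and a colour $l$, there is $I\subset\{1,\dots,b\}$ with $|I|=h$ such that $\{u_i:i\in I\}$ is a $0$-clique and $\{v_i:i\in I\}$ is an $l$-clique. In particular, every set of $2b$ points contains an $l$-clique of size $h$.
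\end{lem}

\begin{proof}
Colour the pairs independently and uniformly at random. For large $b$ there is a prime $q\geq h$ with $b/(2h)\le q\le b/h$. Identify $\{1,\dots,h\}\times\Z/q\Z$ with a subset of $\{1,\dots,b\}$. The graphs of the $q^2$ maps $i\mapsto\alpha+\beta i$, with $\alpha,\beta\in\Z/q\Z$, have size $h$, and two of them share at most one point. Hence, once the $2b$ points and $l$ are fixed, these graphs serve as $I$ independently, each with probability $c=(2d+1)^{-h(h-1)}$. The colouring therefore fails with probability at most $(2d+1)b^{4b}\exp(-cb^2/(4h^2))$, which tends to $0$.
\end{proof}

Suppose that for each $n$ we are given integers $h_n,b_n\geq 2$, to be specified below, and a colouring of the pairs in $\{1,\dots,D_n\}$, where $D_n=b_n^2$, as in Lemma \ref{l:colour}. When $n$ is fixed we omit it from the notation. For a colour $l\neq0$ and $t\in\R^D$, let
$$
|t|_l=\sup\Big(\sum_i\Big(\sum_{j\in A_i}|t_j|^r\Big)^{2/r}\Big)^{1/2},
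$$
the supremum being taken over all families $(A_i)$ of disjoint $l$-cliques of size at most $h$. Given a system $\ba$ on $H$, put $a_{-l}=-a_l$ and
$$
w_l=\exp\big(\nu(a_l-I)\big),\qquad 1\le|l|\le d,
$$
so that $e^{-2\nu}I\le w_l\le I$. For $x=(x_j)\in H^D$ write $\|x\|_p=(\sum_j\|x_j\|^p)^{1/p}$, and define $\|x\|_2$ likewise.

\begin{defn}
Let $X_n[\ba]$ be the space $H^{D}$ with the norm
$$
\|x\|=\max\Big\{\|x\|_p,\ \max_{l\neq0}\big|(\|w_lx_j\|)_{j=1}^D\big|_l\Big\}.
$$
For a sequence of systems $\cA=(\ba_n)$, let $X[\cA]=\big(\sum_n X_n[\ba_n]\big)_{\ell_2}$.
\end{defn}

\begin{lem}\label{l:type}
The space $X[\cA]$ is superreflexive. Moreover, $\big(\sum_{i\geq n}X_i[\ba_i]\big)_{\ell_2}$ has type $r_n$ with a constant $C_n$ which depends only on $d$ and $r_n$.
\end{lem}

\begin{proof}
Each norm $|\cdot|_l$ is $r$-convex with constant one, being a supremum of such seminorms. It also satisfies a lower $2$-estimate with constant one, because subsets of cliques are cliques. The norm of $\ell_p^D$ has the same two properties. Let $W$ be the $\ell_2$-sum, over all $i\geq n$, of the $2d+1$ lattices obtained in this way at stage $i$. Then $W$ is $r_n$-convex and satisfies a lower $2$-estimate, with constants one. By \cite[Theorem 1.f.7]{LT} it is $3$-concave with a universal constant. Thus the lattice $W(\ell_2)$ is $r_n$-convex and $3$-concave. It follows that it is superreflexive and has type $r_n$, with a constant depending only on $r_n$ \cite[1.d.8, 1.f.1 and 1.f.3]{LT}. Finally, the maps $x\mapsto(x,(w_lx)_{l\neq0})$ embed our sum, as a real space, into $W(\ell_2)$ with distortion at most $\sqrt{2d+1}$.
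\end{proof}

We now choose the parameters recursively, and independently of $\cA$. Put $D_0=1$. At stage $n$, first take $h$ so large that
\begin{equation}\label{eq:tau}
\tau:=e^{2\nu}h^{1/p-1/r}\qquad\text{satisfies}\qquad\tau^{1-p/2}\le1/\nu .
\end{equation}
Then take $b$ so large that Lemma \ref{l:colour} applies, $b\geq\nu$, $D\geq D_{n-1}$, $h^{1/2}\le(2b)^{1/p-1/2}$, and
\begin{equation}\label{eq:D}
D_{n-1}^{1/2}D^{1/2}+C_{n+1}D^{1/r_{n+1}}+(2b)^{1/p-1/2}D^{1/2}\le D^{1/p}/\nu .
\end{equation}
This is possible because $D=b^2$ and $p<r_{n+1}<2$.

Since $|t|_l\le h^{1/2}\|t\|_2$, every $x\in X_n[\ba]$ with at most $N$ non-zero coordinates, where $N\geq2b$, satisfies
\begin{equation}\label{eq:euclid}
\|x\|_2\le\|x\|_p\le\|x\|\le N^{1/p-1/2}\|x\|_2 .
\end{equation}
Cliques of different colours share at most one point. Hence, if $x$ is supported on an $l$-clique of size $h$, then
\begin{equation}\label{eq:clique}
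\|x\|=\begin{cases}\|x\|_p&\text{if }l=0,\\
\max\big\{\|x\|_p,\big(\sum_j\|w_lx_j\|^r\big)^{1/r}\big\}&\text{if }l\neq0.\end{cases}
\end{equation}

In the next statement, operations on sequences of systems are performed termwise.

\begin{prop}\label{p:functor}
Let $\cA=(\ba_n)$ and $\cA'=(\ba'_n)$ be sequences of systems.
\begin{enumerate}
\item $X[\cA\oplus\cA']\simeq X[\cA]\oplus X[\cA']$.
\item In the complex case, $\overline{X[\cA]}=X[\overline\cA]$ and $X[\cA]_\R=X[\cA_\R]$.
\item If every $\ba_n$ is diagonal, then $X[\cA]$ has a $1$-unconditional basis.
\item If $\dist(\ba_n,\ba'_n)<e^{-2\nu_n}/\nu_n$ for every $n$, then $X[\cA]\simeq X[\cA']$.
\end{enumerate}
\end{prop}

\begin{proof}
The norm is an increasing function of the numbers $\|x_j\|$ and $\|w_lx_j\|$. This gives (1) and (3), and (2) is clear. For (4), after a unitary conjugation we may assume that $\|a_l-a'_l\|\le e^{-2\nu}/\nu$ at each stage. If $A,A'\le0$, then
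$$
\|e^A-e^{A'}\|=\Big\|\int_0^1e^{tA}(A-A')e^{(1-t)A'}\,dt\Big\|\le\|A-A'\|.
$$
Thus $\|w_l-w'_l\|\le e^{-2\nu}$. It follows that $\frac12\|w_l\xi\|\le\|w'_l\xi\|\le2\|w_l\xi\|$ for every $\xi\in H$.
\end{proof}

Fix $n$, and let $\ba_n=(a_1,\dots,a_d)$ act on $H$. For $1\le j\le D$, let $\iota_j:H\to X[\cA]$ and $P_j:X[\cA]\to H$ be the inclusion and the projection associated with the $j$th coordinate of $X_n[\ba_n]$. Both are contractions. For an operator $T$ on $X[\cA]$ we write $T_{vu}=P_vT\iota_u$.

\begin{thm}\label{t:rigid}
Let $S,T$ be operators on $X[\cA]$. For every $n$ and every $1\le l\le d$,
\begin{align}
\frac1{D}\sum_{j=1}^{D}\|a_lT_{jj}-T_{jj}a_l\|&\le\frac{9\|T\|}{\nu},\label{eq:commute}\\
\frac1{D}\sum_{j=1}^{D}\|(ST)_{jj}-S_{jj}T_{jj}\|&\le\frac{4\|S\|\|T\|}{\nu}.\label{eq:multiply}
\end{align}
\end{thm}

\begin{proof}
We may assume that $\|S\|=\|T\|=1$. Let $(\varepsilon_i)$ be independent random signs. If the indices $u_i$ are distinct and the indices $v_i$ are distinct, then for all $\xi_i\in H$,
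\begin{equation}\label{eq:diagonal}
\Big\|\sum_i\iota_{v_i}T_{v_iu_i}\xi_i\Big\|
=\Big\|\mathbb E\Big(\sum_i\varepsilon_i\iota_{v_i}P_{v_i}\Big)T\Big(\sum_i\varepsilon_i\iota_{u_i}\xi_i\Big)\Big\|
\le\Big\|\sum_i\iota_{u_i}\xi_i\Big\| .
\end{equation}

We first claim that, for each colour $l\neq0$, fewer than $2b$ indices $j$ satisfy $\|w_lT_{jj}w_l^{-1}\|>1$. Otherwise, there is an $l$-clique $A$ of size $h$ consisting of such indices. For $j\in A$ pick $\xi_j$ with $\|w_l\xi_j\|=1<\|w_lT_{jj}\xi_j\|$. We have $\|\xi_j\|\le e^{2\nu}$ and $e^{2\nu}h^{1/p}=\tau h^{1/r}\le h^{1/r}$. So \eqref{eq:clique} gives
$$
\Big\|\sum_{j\in A}\iota_j\xi_j\Big\|=h^{1/r}<\Big\|\sum_{j\in A}\iota_jT_{jj}\xi_j\Big\|,
$$
which contradicts \eqref{eq:diagonal}.

Now let $1\le l\le d$ and consider the entire function $\varphi_j(\zeta)=e^{\zeta a_l}T_{jj}e^{-\zeta a_l}$, complexifying $H$ if it is real. Its norm depends only on $\re\zeta$. By the claim, applied to $l$ and $-l$, for all but at most $4b$ indices $j$ we have $\|\varphi_j(\pm\nu)\|\le1$. For these $j$, the three lines theorem gives $\|\varphi_j\|\le1$ on the strip $|\re\zeta|\le\nu$, and Cauchy's estimate gives
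$$
\|a_lT_{jj}-T_{jj}a_l\|=\|\varphi_j'(0)\|\le1/\nu .
$$
The remaining indices contribute at most $8b/D\le8/\nu$ to the average. This proves \eqref{eq:commute}.

Next we claim that there is $J\subset\{1,\dots,D\}$, omitting fewer than $2b$ points, such that
\begin{equation}\label{eq:small}
\|T_{vu}\|\le\tau\qquad\text{for all distinct }u,v\in J.
\end{equation}
Take a maximal family of disjoint pairs $(u_i,v_i)$ with $u_i\neq v_i$ and $\|T_{v_iu_i}\|>\tau$, and let $J$ be the set of points not in any of these pairs. By maximality, \eqref{eq:small} holds. Choose unit vectors $\xi_i$ with $\|T_{v_iu_i}\xi_i\|>\tau$. If there were at least $b$ pairs, we could take $I$ as in Lemma \ref{l:colour} with $l=1$. Then \eqref{eq:clique} and \eqref{eq:diagonal} would give
$$
h^{1/p}=\Big\|\sum_{i\in I}\iota_{u_i}\xi_i\Big\|\geq\Big\|\sum_{i\in I}\iota_{v_i}T_{v_iu_i}\xi_i\Big\|>e^{-2\nu}\tau h^{1/r}=h^{1/p},
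$$
which is absurd. The claim follows.

Put $\Delta_j=(ST)_{jj}-S_{jj}T_{jj}=P_jS(I-\iota_jP_j)T\iota_j$, and note that $\|\Delta_j\|\le1$. For $j\in J$, let $\xi_j\in H$ be any unit vector and $y_j=(I-\iota_jP_j)T\iota_j\xi_j$. Averaging over signs as in \eqref{eq:diagonal}, we get
\begin{equation}\label{eq:average}
\Big(\sum_{j\in J}\|\Delta_j\xi_j\|^p\Big)^{1/p}\le\Big\|\sum_{j\in J}\iota_jP_jSy_j\Big\|\le\mathbb E\Big\|\sum_{j\in J}\varepsilon_jy_j\Big\| .
\end{equation}
Split each $y_j$ into four parts of norm at most one. They are supported, respectively, on the stages before $n$, on the stages after $n$, on the coordinates of stage $n$ outside $J$, and on those in $J$. We estimate the first and third parts by \eqref{eq:euclid} and the parallelogram law, and the second by Lemma \ref{l:type}. Their contributions to the right side of \eqref{eq:average} are then bounded by the three terms on the left of \eqref{eq:D}. The fourth part $y'_j$ has all its coordinates of norm at most $\tau$, by \eqref{eq:small}. Hence $\|y'_j\|_2^2\le\tau^{2-p}\|y'_j\|_p^p\le\tau^{2-p}$, and \eqref{eq:euclid} and \eqref{eq:tau} yield
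$$
\mathbb E\Big\|\sum_{j\in J}\varepsilon_jy'_j\Big\|\le D^{1/p-1/2}\big(D\tau^{2-p}\big)^{1/2}\le D^{1/p}/\nu .
$$
Since the $\xi_j$ were arbitrary, $\big(D^{-1}\sum_{j\in J}\|\Delta_j\|^p\big)^{1/p}\le2/\nu$. By H\"older's inequality, the left side of \eqref{eq:multiply} is at most $2/\nu+2b/D\le4/\nu$.
\end{proof}

\section{Weighted shifts}\label{s:shifts}

In this section and the next, we fix $m\in\N$ and $s\in\{1,2\}$, and we put $d=4s+1$. All systems act on complex Hilbert spaces. The value $s=1$ will lead to complex Banach spaces and $s=2$ to real ones. When $s=1$, the variable $z_2$ is to be omitted from the formulas.

Let $B$ be the closed unit polydisc in $\C^s$, with interior $B^\circ$ and topological boundary $\partial B$, which is a sphere of dimension $2s-1$. For $z\in B$, let
$$
\mu(z)=(z_1^m,z_2),\qquad\kappa(z)=\prod_{i=1}^s(1-|z_i|^2).
$$
Identifying $\C^s\times\C^s\times\R$ with $\R^d$, define $\gamma_0,\gamma_1:B\to[-1,1]^d$ by
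$$
\gamma_0(z)=(z,0,0),\qquad\gamma_1(z)=\big(\mu(z),\kappa(z)z,\kappa(z)\big),
$$
and put $\Sigma=\gamma_1(B)$. The map $\gamma_1$ is injective on $B^\circ$ and agrees with $\gamma_0\circ\mu$ on $\partial B$. Thus $\Sigma$ consists of the sphere $\gamma_0(\partial B)$ and one cell attached to it by a map of degree $m$.

\begin{defn}
A system is \emph{trivial} if it is diagonal and all but finitely many of its joint eigenvalues, counted with multiplicity, lie in $\Sigma$. For two sequences of systems indexed by $M\in\N$, we write $\ba_M\approx\ba'_M$ if $\dist(\ba_M,\ba'_M)\to0$. We write $\ba_M\sim\ba'_M$ if $\ba_M\oplus\bn_M\approx\ba'_M\oplus\bn'_M$ for some trivial systems $\bn_M$, $\bn'_M$.
\end{defn}

Both are equivalence relations compatible with finite direct sums. The system on the zero space is denoted by $0$.

Let $V_M$ be the weighted shift on $\ell_2$ given by $V_Me_t=\min\{1,t/M\}e_{t+1}$ for $t\geq1$. If $s=1$, put $Z_1=V_M$. If $s=2$, put $Z_1=V_M\otimes I$ and $Z_2=I\otimes V_M$ on $\ell_2\otimes\ell_2$. Let $\bt_M$ be the system formed by the real and imaginary parts of $Z_1,\dots,Z_s$, followed by $2s+1$ zeros. Since the $Z_i$ have real matrices, $\overline{\bt_M}$ is unitarily equivalent to the system obtained in the same way from the adjoints $Z_i^*$.

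The following lemma is an instance of Berg's technique \cite{Berg}.

\begin{lem}\label{l:berg}
There are contractions $N_M$ on $\ell_2\oplus\ell_2$ such that $\|N_M-V_M\oplus V_M^*\|\to0$, and each $N_M$ has an orthonormal basis of eigenvectors, all but finitely many of them with unimodular eigenvalues.
\end{lem}

\begin{proof}
Identify $\ell_2\oplus\ell_2$ with $\ell_2(\Z)$ through $(e_t,0)\mapsto e_t$ and $(0,e_t)\mapsto e_{1-t}$. Then $V_M\oplus V_M^*=S\Lambda$, where $S$ is the bilateral shift and $\Lambda e_t=\min\{1,|t|/M\}e_t$. Let $M\geq4$ and $L=\lfloor\sqrt M\rfloor$. For $k\geq0$ and $0\le t<L$, put $\theta_t=\pi t/(2L-2)$ and
\begin{align*}
u_{k,t}&=\cos\theta_t\,e_{kL+t}+\sin\theta_t\,e_{-(k+1)L+t},\\
v_{k,t}&=-\sin\theta_t\,e_{kL+t}+\cos\theta_t\,e_{-(k+1)L+t}.
\end{align*}
These vectors form an orthonormal basis. Define $S'u_{k,t}=u_{k,t+1}$ and $S'v_{k,t}=v_{k,t+1}$ for $t<L-1$, and let $S'=S$ on the vectors with $t=L-1$. On each plane $[u_{k,t},v_{k,t}]$, the operator $S^{-1}S'$ is a rotation through an angle at most $\pi/(2L-2)$. So $S'$ is unitary and $\|S-S'\|\le\pi/(2L-2)$. We have $S'u_{0,L-1}=u_{0,0}$ and, for $k\geq1$,
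$$
S'u_{k,L-1}=v_{k-1,0},\qquad S'v_{k-1,L-1}=-u_{k,0}.
$$
Hence $S'$ preserves the finite-dimensional spaces $G_0=[u_{0,t}]_t$ and $G_k=[u_{k,t},v_{k-1,t}]_t$, $k\geq1$, whose orthogonal sum is $\ell_2(\Z)$. Let $\Lambda'$ be multiplication by $\lambda_k=\min\{1,kL/M\}$ on $G_k$. Both $\Lambda$ and $\Lambda'$ preserve each plane $[u_{k,t},v_{k,t}]$, and their eigenvalues there lie in $[\lambda_k,\lambda_{k+1}]$. Thus $\|\Lambda-\Lambda'\|\le L/M$, and $N_M=S'\Lambda'$ has the required properties.
\end{proof}

Let $N$ denote $N_M$ if $s=1$, and the pair $(N_M\otimes I,I\otimes N_M)$ if $s=2$. Its joint eigenvalues lie in $B$, and all but finitely many lie in $\partial B$. Let $P$ be the orthogonal projection onto $(\ell_2\oplus0)^{\otimes s}$, which we identify with the space of $\bt_M$. For $f\in C(B)$, let $f_M$ and $f_M^\perp$ be the compressions of $f(N)$ to the range and to the kernel of $P$. By Lemma \ref{l:berg} and the Stone--Weierstrass theorem, $\|Pf(N)-f(N)P\|\to0$ as $M\to\infty$. Therefore $f\mapsto(f_M)_M$ defines a unital $*$-homomorphism from $C(B)$ into $\cQ$, which sends $z_i$ to the class of $Z_i$.

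Call a continuous map $f:B\to[-1,1]^d$ \emph{admissible} if $f(\partial B)\subset\Sigma$. Working coordinatewise we obtain systems $f_M$, $f_M^\perp$ and $f(N)$. The last one is trivial, and
\begin{equation}\label{eq:complement}
f_M\oplus f_M^\perp\approx f(N).
\end{equation}

\begin{lem}\label{l:homotopy}
Let $f,g$ be admissible maps.
\begin{enumerate}
\item If $f(B)\subset\Sigma$, then $f_M\sim0$.
\item If $f$ and $g$ are homotopic through admissible maps, then $f_M\sim g_M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In this case the countably infinite multiple $\infty f(N)$ is trivial. By \eqref{eq:complement},
$$
f_M\oplus\infty f(N)\approx f_M\oplus\infty f_M\oplus\infty f_M^\perp\approx\infty f(N).
$$

(2) Given $\delta>0$, choose admissible maps $f=f^0,f^1,\dots,f^k=g$ such that consecutive ones differ by at most $\delta$ in every coordinate. The system $\bn_M=\bigoplus_{i=1}^kf^i(N)$ is trivial. Using \eqref{eq:complement} and rearranging the summands, we have
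$$
f_M\oplus\bn_M\approx g_M\oplus\bigoplus_{i=1}^k\big(f^{i-1}_M\oplus(f^i)_M^\perp\big),\qquad
g_M\oplus\bn_M\approx g_M\oplus\bigoplus_{i=1}^k\big(f^{i}_M\oplus(f^i)_M^\perp\big).
$$
Hence $\limsup_M\dist(f_M\oplus\bn_M,g_M\oplus\bn_M)\le\delta$. To conclude, let $\delta$ tend to zero sufficiently slowly with $M$.
\end{proof}

\begin{lem}\label{l:relations}
We have $m\bt_M\sim0$. Moreover, $\overline{\bt_M}\sim(m-1)\bt_M$ if $s=1$, and $\overline{\bt_M}\sim\bt_M$ if $s=2$.
\end{lem}

\begin{proof}
Note that $\bt_M\approx(\gamma_0)_M$. For $1\le i\le m$ and $t\geq1$, the operator $V_{mM}^m$ sends $e_{m(t-1)+i}$ to a multiple of $e_{mt+i}$. The coefficient is a product of $m$ numbers in $[0,1]$, each within $1/M$ of $\min\{1,t/M\}$. So, up to unitary equivalence, $V_{mM}^m$ is within $m/M$ of the direct sum of $m$ copies of $V_M(V_M^*V_M)^{(m-1)/2}$. Writing $\mu'(z)=(z_1|z_1|^{m-1},z_2)$, we deduce that
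$$
(\gamma_0\circ\mu)_{mM}\approx m\,(\gamma_0\circ\mu')_M .
$$
The linear homotopies from $\gamma_0\circ\mu'$ to $\gamma_0$, and from $\gamma_0\circ\mu$ to $\gamma_1$, consist of admissible maps. By Lemma \ref{l:homotopy}, $m\bt_M\sim(\gamma_1)_{mM}\sim0$.

If $s=1$, then $\bt_M\oplus\overline{\bt_M}\approx\gamma_0(N)\sim0$ by Lemma \ref{l:berg}. Hence $\overline{\bt_M}\sim\overline{\bt_M}\oplus m\bt_M\sim(m-1)\bt_M$. If $s=2$, then $\overline{\bt_M}\approx(\gamma_0\circ c)_M$, where $c(z)=(\overline z_1,\overline z_2)$. The map $c$ is joined to the identity by a path of rotations of $\R^4$. Rescaling these radially gives a homotopy of maps $B\to B$ which preserve $\partial B$. Lemma \ref{l:homotopy} now yields $\overline{\bt_M}\sim\bt_M$.
\end{proof}

In what follows we identify $\Z/m\Z$ with $\{0,\dots,m-1\}$.

\begin{prop}\label{p:law}
Let $\delta>0$. For every sufficiently large $M$ there is a trivial system $\bn$, on an infinite-dimensional space, such that the systems $\ba(k)=k\bt_M\oplus\bn$, $k\in\Z/m\Z$, satisfy
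$$
\dist\big(\ba(k)\oplus\ba(k'),\ba(k+k')\big)<\delta,\qquad\dist\big(\overline{\ba(k)},\ba((-1)^sk)\big)<\delta
$$
for all $k,k'\in\Z/m\Z$.
\end{prop}

\begin{proof}
Put $\delta'=\delta/5$. We first show that for every trivial system $\bn'$ there is a trivial system $\bn$ with
\begin{equation}\label{eq:absorb}
\dist(\bn\oplus\bn,\bn)\le\delta',\qquad\dist(\bn'\oplus\bn,\bn)\le\delta'.
\end{equation}
Let $(x_\alpha)$ be the joint eigenvalues of $\bn'$. Choose $y_\alpha\in\Sigma$, with $y_\alpha=x_\alpha$ whenever $x_\alpha\in\Sigma$. Let $\bn$ be the diagonal system with joint eigenvalues
$$
x_{\alpha,i}=x_\alpha+\min\{1,\tfrac12\delta'\log_2i\}\,(y_\alpha-x_\alpha),\qquad i\geq1.
$$
Only finitely many of these lie outside $\Sigma$. Also $x_{\alpha,1}=x_\alpha$, and $\|x_{\alpha,i}-x_{\alpha,i'}\|_\infty\le\delta'$ when $i\le i'\le2i$. The maps $i\mapsto2i-1$ and $i\mapsto2i$ give the first inequality in \eqref{eq:absorb}, and the map $i\mapsto i+1$ gives the second. By taking direct sums, a single $\bn$ on an infinite-dimensional space can be made to work for any finite collection of systems $\bn'$.

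Now consider the finitely many pairs $(\mathbf x,\mathbf y)$ of the form
$$
\big(k\bt_M\oplus k'\bt_M,\ (k+k')\bt_M\big)\qquad\text{or}\qquad\big(k\overline{\bt_M},\ ((-1)^sk)\bt_M\big),
$$
where the multiplicities are reduced modulo $m$. By Lemma \ref{l:relations}, if $M$ is large, then for each pair there are trivial systems $\bn',\bn''$ with $\dist(\mathbf x\oplus\bn',\mathbf y\oplus\bn'')\le\delta'$. Take $\bn$ satisfying \eqref{eq:absorb} for all these $\bn'$ and $\bn''$. Then $\dist(\mathbf x\oplus\bn,\mathbf y\oplus\bn)\le3\delta'$. The statement follows, since $\dist(\bn\oplus\bn,\bn)\le\delta'$ and $\dist(\overline\bn,\bn)=0$.
\end{proof}

\section{An index obstruction}\label{s:index}

We keep the notation of Section \ref{s:shifts}. Define $U:B\to M_s(\C)$ by
$$
U(z)=z_1\quad\text{if }s=1,\qquad U(z)=\begin{pmatrix}z_1&-\overline z_2\\ z_2&\overline z_1\end{pmatrix}\quad\text{if }s=2.
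$$
This function is invertible on $\partial B$, so it defines $[U]\in K_1(C(\partial B))$. Put $\beta=\partial[U]\in K_0(C_0(B^\circ))$. Let $\Omega=\gamma_0(B)\cup\Sigma$. The complement of the sphere $\gamma_0(\partial B)$ in $\Omega$ is the disjoint union of the two open cells $\gamma_0(B^\circ)=\Omega\setminus\Sigma$ and $\gamma_1(B^\circ)$. Let $j_0,j_1:C_0(B^\circ)\to C(\Omega)$ be the corresponding maps of extension by zero.

\begin{lem}\label{l:divisible}
In $K_0(C(\Omega))$ we have $(j_0)_*\beta+m\,(j_1)_*\beta=0$.
\end{lem}

\begin{proof}
Consider the extension
$$
0\to C_0(B^\circ)\oplus C_0(B^\circ)\to C(\Omega)\to C(\gamma_0(\partial B))\to0 .
$$
The pullbacks of $U\circ\gamma_0^{-1}$ to $\partial B$ under $\gamma_0$ and $\gamma_1$ are $U$ and $U\circ\mu$. Since $\mu$ has degree $m$ on the sphere $\partial B$, we have $[U\circ\mu]=m[U]$. By naturality, the index map of the extension sends $[U\circ\gamma_0^{-1}]$ to $(\beta,m\beta)$. By exactness, this element vanishes in $K_0(C(\Omega))$.
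\end{proof}

Let $U(Z)$ be the operator obtained from $U$ by replacing $z_i$ with $Z_i$ and $\overline z_i$ with $Z_i^*$. Define $U(Z^*)$ in the same way, with the roles of $Z_i$ and $Z_i^*$ interchanged.

\begin{lem}\label{l:fredholm}
If $s=1$, then $\ind U(Z)=-1$. If $s=2$, then $\ind U(Z)=\ind U(Z^*)=1$.
\end{lem}

\begin{proof}
The operator $V_M$ is bounded below and $\dim\ker V_M^*=1$, which settles the case $s=1$. If $s=2$, then $Z_1$ commutes with $Z_2$ and $Z_2^*$, and so
\begin{align*}
U(Z)^*U(Z)&=\diag(Z_1^*Z_1+Z_2^*Z_2,\ Z_1Z_1^*+Z_2Z_2^*),\\
U(Z)U(Z)^*&=\diag(Z_1Z_1^*+Z_2^*Z_2,\ Z_1^*Z_1+Z_2Z_2^*).
\end{align*}
The four entries are diagonal operators with only finitely many eigenvalues below $1$. The kernel of $Z_1Z_1^*+Z_2Z_2^*$ is one-dimensional and the other three entries are injective. Passing from $Z$ to $Z^*$ only interchanges the two entries in each line.
\end{proof}

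Consider a system $\ba=k\bt_M\oplus\bn$ with $\bn$ trivial. Its \emph{core} is the finite rank orthogonal projection $\Pi$ onto the span of the following vectors: the vectors $e_{t_1}\otimes\dots\otimes e_{t_s}$ with all $t_i\le M$, in each copy of $\bt_M$, and the eigenvectors of $\bn$ with joint eigenvalue outside $\Sigma$.

\begin{prop}\label{p:obstruction}
Let $\K=\C$ if $s=1$, and $\K=\R$ if $s=2$. For every $\lambda\geq1$ there are $0<\eta\le1$ and $M_0\in\N$ with the following property. Let $M\geq M_0$, $0<k<m$, and let $\ba=k\bt_M\oplus\bn$ act on $H$, where $\bn$ is trivial. Let $\Pi$ be the core of $\ba$. Then there are no $\K$-linear operators $q,\rho$ on $H$, of norm at most $\lambda$ and with $q$ of finite rank, for which all the operators
\begin{equation}\label{eq:errors}
a_lq-qa_l,\qquad a_l\rho-\rho a_l,\qquad q^2-q,\qquad\Pi\rho\Pi,\qquad(q+\rho^2-I)\Pi
\end{equation}
$(1\le l\le d)$ have norm at most $\eta$.
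\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of counterexamples, indexed by $n$, in which $M\to\infty$ and the operators \eqref{eq:errors} tend to zero. We may assume that $k$ is constant. If $s=2$, we regard each $H$ as a real Hilbert space and complexify it, together with all the operators. In this case $\ba$ becomes
$$
(k\bt_M\oplus k\overline{\bt_M})\oplus(\bn\oplus\overline\bn).
$$
The canonical conjugation $C$ of the complexification commutes with the $a_l$, with $q$, and with the projections onto these two summands. For both values of $s$ we call the two summands of $\ba$ the \emph{shift part} and the \emph{diagonal part}. We work in the algebra $\cQ$ of this sequence of Hilbert spaces, and use the same letter for a sequence and for its class.

Since $\|V_M^*V_M-V_MV_M^*\|\le2/M$, the $a_l$ commute in $\cQ$. They define a unital $*$-homomorphism $\phi:C([-1,1]^d)\to\cQ$, whose range commutes with $q$ and $\rho$. It has the form
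$$
\phi(f)=\sigma(f\circ\gamma_0)\oplus\omega(f).
$$
Here $\omega$ is given termwise by the functional calculus of the diagonal part, and $\sigma$ is the homomorphism on $C(B)$ defined by the shift part.

Let $f$ be a real function vanishing on $\Sigma$, and put $x=\phi(f)$. Then $f\circ\gamma_0$ vanishes on $\partial B$, so it belongs to the closed ideal generated by $\kappa$. Now $\sigma(\kappa)$ is supported on the core, because $I-V_M^*V_M$ and $I-V_MV_M^*$ are supported on $[e_1,\dots,e_M]$. The same is true of $\omega(f)$. Hence $x=\Pi x\Pi$. It follows that $\rho x^2=x\rho x=x\Pi\rho\Pi x=0$, so $(\rho x)(\rho x)^*=0$ and $\rho x=0$. As $(q+\rho^2-1)x=0$, we conclude that $qx=x$.

The element $q\in\cJ$ is an idempotent, so the spectrum of $qq^*$ is contained in $\{0\}\cup[1,\infty)$. Thus $\tilde q=\min\{1,qq^*\}$, defined by functional calculus, is a projection in $\cJ$ with $\tilde qq=q$. It commutes with the range of $\phi$, and
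\begin{equation}\label{eq:unit}
\tilde q\,\phi(f)=\phi(f)\qquad\text{whenever }f|_\Sigma=0.
\end{equation}

We now remove the eigenvalues of the diagonal part which stay away from $\Sigma$. Let $f_0$ be the distance to $\Sigma$, and let $y_n$ be the finite rank operator which is $0$ on the shift part and is $f_0$ applied to the diagonal part. Let $(\tilde q_n)$ represent $\tilde q$. By \eqref{eq:unit} there are positive numbers $\delta_n\to0$ with $\|(1-\tilde q_n)y_n\|\le\delta_n^2$. The spectral projection $\chi_n$ of $y_n$ for $[\delta_n,\infty)$ then satisfies $\|(1-\tilde q_n)\chi_n\|\le\delta_n$. So $\chi=(\chi_n)$ is a subprojection of $\tilde q$ which commutes with the range of $\phi$, and
$$
\psi(f)=(\tilde q-\chi)\phi(f)
$$
defines a $*$-homomorphism with values in $\cJ$. The joint eigenvalues not removed by $\chi_n$ lie within $\delta_n$ of $\Sigma$. Therefore, if $f|_\Sigma=0$, then
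$$
\psi(f)=(1-\chi)\phi(f)=\sigma(f\circ\gamma_0)\oplus0 .
$$
In particular, $\psi$ annihilates the functions vanishing on $\Omega$. It can thus be regarded as a $*$-homomorphism $\psi:C(\Omega)\to\cJ$, and $\psi\circ j_0$ is the restriction of $\sigma\oplus0$ to $C_0(B^\circ)$.

By naturality of the index map, \eqref{eq:index} and Lemma \ref{l:fredholm}, $\rk(\psi j_0)_*\beta$ is the constant sequence $-k$ if $s=1$, and the constant sequence $2k$ if $s=2$. On the other hand, Lemma \ref{l:divisible} gives
\begin{equation}\label{eq:divides}
\rk(\psi j_0)_*\beta=-m\,\rk(\psi j_1)_*\beta .
\end{equation}
If $s=1$, then $m$ divides $k$, which is a contradiction.

If $s=2$, the same contradiction follows from \eqref{eq:divides} once we check that $\rk(\psi j_1)_*\beta$ is a sequence of even integers. Let $|z|$ be the Euclidean norm, so that $U^*U=UU^*=|z|^2I_2$. By the definition of the index map, $\beta=[\mathfrak p]-[\mathfrak p_0]$, where $\mathfrak p_0=\diag(I_2,0)$, $\mathfrak p(z)=\mathfrak p_0$ for $|z|\geq1$, and
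$$
\mathfrak p(z)=\begin{pmatrix}|z|^2I_2&\sqrt{1-|z|^2}\,U(z)\\ \sqrt{1-|z|^2}\,U(z)^*&(1-|z|^2)I_2\end{pmatrix}\qquad\text{for }|z|\le1.
$$
Transfer $\mathfrak p$ to the cell $\gamma_1(B^\circ)$ and extend it by $\mathfrak p_0$ to the rest of $\Omega$. Then $(\psi j_1)_*\beta=[\psi(\mathfrak p)]-[\psi(\mathfrak p_0)]$, a difference of projections in $M_4(\cJ)$.

Every $U(z)$ commutes with the antiunitary map $\mathfrak j(\zeta_1,\zeta_2)=(-\overline\zeta_2,\overline\zeta_1)$. Moreover $C\psi(f)C=\psi(\overline f)$, since $C$ commutes with $\tilde q$, $\chi$ and the $a_l$. Hence both projections are invariant under conjugation by the antiunitary $\Theta=C\otimes(\mathfrak j\oplus\mathfrak j)$, which satisfies $\Theta^2=-I$. Lift either of them to finite rank projections $F_n$. The spectral projections of $\frac12(F_n+\Theta F_n\Theta^{-1})$ for $(\frac12,1]$ form another lift, and these commute with $\Theta$. Their ranges are vector spaces over the quaternions, so they have even complex dimension. This completes the proof.
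\end{proof}

\section{Groups of Banach spaces}\label{s:groups}

Let $\mathfrak c$ be the cardinality of the continuum and
$$
\Gamma=\prod_{n\geq1}\Z/n!\,\Z\ \Big/\ \bigoplus_{n\geq1}\Z/n!\,\Z .
$$

\begin{lem}\label{l:group}
Every abelian group of cardinality at most $\mathfrak c$ embeds into $\Gamma$.
\end{lem}

\begin{proof}
Such a group embeds into a divisible group of cardinality at most $\mathfrak c$. By the structure theorem for divisible groups, it embeds into the direct sum of $\mathfrak c$ copies of $\mathbb Q\oplus\mathbb Q/\Z$. For an infinite set $A\subset\N$, let $\Gamma_A$ consist of the classes of sequences supported on $A$. If $x\in\mathbb Q$, the sequences $((n-1)!\,x)_{n\in A}$ and $(n!\,x)_{n\in A}$ are eventually integer valued, so they define elements of $\Gamma_A$. This gives embeddings of $\mathbb Q$ and of $\mathbb Q/\Z$, respectively. Their images meet only in $0$, since one is torsion-free and the other is a torsion group. Finally, let $A$ run through an almost disjoint family of cardinality $\mathfrak c$. The sum of the corresponding subgroups $\Gamma_A$ is direct.
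\end{proof}

\begin{thm}\label{t:main}
Let $\K$ be $\R$ or $\C$, and let $G$ be an abelian group of cardinality at most $\mathfrak c$. There are pairwise non-isomorphic separable superreflexive Banach spaces $(E_g)_{g\in G}$ over $\K$ with the following properties.
\begin{enumerate}
\item $E_g\oplus E_{g'}\simeq E_{g+g'}$ for all $g,g'\in G$.
\item $E_0$ has an unconditional basis.
\item If $g\neq0$, then $E_g$ fails the $\pi$-property and is not isomorphic to a Banach lattice. In particular, it has no basis and no finite-dimensional decomposition.
\item If $\K=\C$, then $\overline{E_g}\simeq E_{-g}$ for all $g\in G$.
\item If $\K=\R$ and $2g=0$, then $(E_g)_\C$ has an unconditional basis.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{l:group} we may assume that $G=\Gamma$. Let $s=1$ if $\K=\C$ and $s=2$ if $\K=\R$, and put $d=4s+1$. For each $n$, let $\eta_n$ and $M_{0,n}$ be given by Proposition \ref{p:obstruction} for $m=n!$ and $\lambda=n$. We carry out the construction of Section \ref{s:construction} with $\nu_n=n/\eta_n$. Next, apply Proposition \ref{p:law} with $m=n!$, $\delta=e^{-2\nu_n}/\nu_n$ and some $M\geq M_{0,n}$. This provides systems $\ba_n(k)$, $k\in\Z/n!\,\Z$. For $g\in\Gamma$, represented by a sequence $(k_n)$, define the complex space
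$$
Y_g=X\big[(\ba_n(k_n))_n\big].
$$
Each summand $X_n[\ba_n(k_n)]$ is isomorphic to $\ell_2$, so the isomorphism class of $Y_g$ does not depend on the representative. By Lemma \ref{l:type} and Proposition \ref{p:functor}, these spaces are superreflexive, $Y_0$ has an unconditional basis, and
$$
Y_g\oplus Y_{g'}\simeq Y_{g+g'},\qquad\overline{Y_g}\simeq Y_{(-1)^sg}.
$$
Put $E_g=Y_g$ if $\K=\C$, and $E_g=(Y_g)_\R$ if $\K=\R$. If $(x_j)$ is an unconditional basis of a complex space, the vectors $x_j$, $ix_j$ form one of the underlying real space. So (1), (2) and (4) hold. If $\K=\R$, then \eqref{eq:complexify} gives $(E_g)_\C\simeq Y_g\oplus\overline{Y_g}\simeq Y_{2g}$, which proves (5).

Suppose that (3) fails for some $g\neq0$. Let $(Q_i)$, $(R_i)$ be the operators on $E_g$ given by Lemma \ref{l:QR}, and let $\lambda\geq1$ bound their norms. Since $k_n\neq0$ for infinitely many $n$, we can fix $n\geq36d\lambda+16\lambda^2$ with $k_n\neq0$. Write $\ba_n(k_n)=(a_1,\dots,a_d)$ and let $\Pi$ be its core. As $\Pi$ has finite rank, for large $i$ the operators $Q=Q_i$ and $R=R_i$ satisfy
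\begin{equation}\label{eq:core}
\|\Pi R_{jj}\Pi\|\le\eta_n,\qquad\big\|\big(Q_{jj}+(R^2)_{jj}-I\big)\Pi\big\|\le\eta_n/2
\end{equation}
for all $1\le j\le D_n$. By Proposition \ref{p:functor}(2), Theorem \ref{t:rigid} applies to operators on $E_g$ over either field. It shows that the average over $j$ of
$$
\sum_{l=1}^d\big(\|a_lQ_{jj}-Q_{jj}a_l\|+\|a_lR_{jj}-R_{jj}a_l\|\big)+\|Q_{jj}-(Q_{jj})^2\|+\|(R^2)_{jj}-(R_{jj})^2\|
$$
is at most $(18d\lambda+8\lambda^2)/\nu_n\le\eta_n/2$. Choose $j$ for which this sum is at most $\eta_n/2$. The operators $q=Q_{jj}$ and $\rho=R_{jj}$ have norm at most $n$, and $q$ has finite rank. By the choice of $j$ and \eqref{eq:core}, all the operators \eqref{eq:errors} have norm at most $\eta_n$. This contradicts Proposition \ref{p:obstruction}, and (3) is proved.

Finally, if $E_g\simeq E_{g'}$, then adding $E_{-g'}$ to both sides gives $E_{g-g'}\simeq E_0$. By (2) and (3), $g=g'$.
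\end{proof}

\begin{cor}\label{c:roots}
For every $m\geq2$, and over either field, there is a separable superreflexive space $E$ for which the following are equivalent for $k\in\N$:
\begin{enumerate}
\item $E^k$ has a basis,
\item $E^k$ has an unconditional basis,
\item $E^k$ is isomorphic to a Banach lattice,
\item $m$ divides $k$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $G=\Z/m\Z$ and $E=E_1$.
\end{proof}

\begin{rem}
There are only $\mathfrak c$ separable Banach spaces up to isomorphism, so Theorem \ref{t:main} cannot hold for larger groups. Note also that each $E_g$ is isomorphic to a complemented subspace of $E_0$, and that $E_g\oplus E_0^k\simeq E_g$ for all $k$. Hence $g\mapsto[E_g]$ embeds $G$ into the $K_0$-group of the algebra of operators on $E_0$. For $G=\Gamma$, this single $K_0$-group contains every abelian group of cardinality at most $\mathfrak c$.
\end{rem}

\section{Change of scalars and $\fbl_\C[E]$}\label{s:scalars}

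We can now answer questions (a) and (b) from the Introduction.

\begin{cor}\label{c:complex}
There is a superreflexive complex Banach space $E$ such that $E_\R$ has an unconditional basis, while $E$ has no basis and is not isomorphic to a complex Banach lattice.
\end{cor}

\begin{proof}
Apply Theorem \ref{t:main} with $\K=\C$ and $G=\Z$, and let $E=E_1\oplus E_1\simeq E_2$. As a real space, $E$ coincides with $E_1\oplus\overline{E_1}\simeq E_0$.
\end{proof}

\begin{cor}\label{c:real}
There is a superreflexive real Banach space $F$ such that $F_\C$ and $F\oplus F$ have unconditional bases, while $F$ has no basis and is not isomorphic to a Banach lattice.
\end{cor}

\begin{proof}
Apply Theorem \ref{t:main} with $\K=\R$ and $G=\Z/2\Z$, and let $F=E_1$.
\end{proof}

\begin{rem}
Take $\K=\C$ and $G=\R$. Writing $E_g\simeq E_{g/2}\oplus E_{g/2}$, the proof of Corollary \ref{c:complex} shows that every $E_g$ is real isomorphic to $E_0$. Thus a real space with an unconditional basis can carry continuum many non-isomorphic complex structures without a basis. This should be compared with \cite[Question 4]{Cuellar}, which asks whether such a space can have more than one complex structure.
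\end{rem}

We finish with free complex Banach lattices. By \cite[Section 3]{dHT}, $\fbl_\C[E]$ is the complexification of $\fbl[E_\R]$, a lattice of functions on $(E_\R)^*$, equipped with the norm
\begin{equation}\label{eq:fbl}
\|f\|=\sup\Big\{\sum_{j=1}^k|f(\re z_j^*)|:\ k\in\N,\ z_1^*,\dots,z_k^*\in E^*,\ \sup_{z\in B_E}\sum_{j=1}^k|z_j^*(z)|\le1\Big\}.
\end{equation}
The argument by which \cite[Section 4]{dHT} identifies $\fbl_\C[E]$ with $\fbl_\C[\overline E]$ can be applied to just one summand of an $\ell_1$-sum.

\begin{lem}\label{l:fbl}
For all complex Banach spaces $X$ and $Y$, the lattices $\fbl_\C[X\oplus_1Y]$ and $\fbl_\C[X\oplus_1\overline Y]$ are lattice isometric.
\end{lem}

\begin{proof}
The two sums have the same underlying real space. The map $(x^*,y^*)\mapsto(x^*,\overline{y^*(\cdot)})$ is a bijection between their duals which preserves real parts. For $z_j^*=(x_j^*,y_j^*)$, the inner supremum in \eqref{eq:fbl} equals
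$$
\max\Big\{\sup_{x\in B_X}\sum_j|x_j^*(x)|,\ \sup_{y\in B_Y}\sum_j|y_j^*(y)|\Big\},
$$
and this is also preserved. Hence the two norms coincide.
\end{proof}

\begin{cor}
There are superreflexive complex Banach spaces $E$ and $F$ such that $\fbl_\C[E]$ and $\fbl_\C[F]$ are lattice isometric, $E$ has an unconditional basis, and $F$ has no basis and is not isomorphic to a Banach lattice.
\end{cor}

\begin{proof}
With $E_1$ as in the proof of Corollary \ref{c:complex}, take $E=E_1\oplus_1\overline{E_1}$ and $F=E_1\oplus_1E_1$, and apply Lemma \ref{l:fbl}.
\end{proof}

\begin{rem}
It is proved in \cite[Section 4]{dHT} that if $E^*$ and $F^*$ are smooth and $\fbl_\C[E]$ is lattice isometric to $\fbl_\C[F]$, then $E$ is isometric to $F$ or to $\overline F$. In the preceding corollary $E$ is not even isomorphic to either of them, so the smoothness hypothesis cannot be dropped.
\end{rem}

\end{document}
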